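# A closed formula for the boundary singularity of the Bergman and Szegő kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fefferman, Bailey–Eastwood–Graham and Hirachi proved that, for special defining functions, the singularity of the Bergman kernel of a strictly pseudoconvex domain can be expanded in Weyl functionals of the ambient metric. These functionals have been identified only in low weight. We determine them in every weight and dimension. Our formula holds for every defining function, and the same coefficients give the Szegő kernel and the weighted Bergman kernels.

## 1. Introduction

Let $\Omega\subset\mathbb C^n$, $n\ge2$, be a bounded strictly pseudoconvex domain with $C^\infty$ boundary. Let $r$ be a smooth defining function, positive in $\Omega$, and put
$$J[r]=(-1)^n\det\begin{pmatrix}r&r_{\bar j}\\ r_i&r_{i\bar j}\end{pmatrix},\qquad r_\#=|z_0|^2r(z).$$
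Near $\mathbb C^*\times\partial\Omega$, the function $r_\#$ is the potential of a Lorentz–Kähler metric, the *ambient metric*.

For a Kähler metric $g$ of any signature, write $R^{(p,q)}=\bar\nabla^{q-2}\nabla^{p-2}R$, $\Delta=g^{a\bar b}\partial_a\partial_{\bar b}$ and $S=-\Delta\log|\det g|$. A *Weyl polynomial* of weight $w$ is a linear combination of complete contractions of $R^{(p_1,q_1)}\otimes\dots\otimes R^{(p_d,q_d)}$ with $\sum p_i-d=w$. Evaluating a Weyl polynomial $W$ on the ambient metric at $z_0=1$ gives the *Weyl functional* $W[r]$.

### 1.1. Previous results

Fefferman [F1] proved that the Bergman kernel on the diagonal is $\varphi r^{-n-1}+\psi\log r$ with $\varphi,\psi\in C^\infty(\overline\Omega)$. There exist Weyl functionals $W_k$ of weight $k$, depending on $n$, such that
$$\varphi=\sum_{k=0}^nW_k[r]\,r^k+O(r^{n+1}),\qquad \psi\sim\sum_{k\ge0}W_{n+1+k}[r]\,r^k. \tag{1.1}$$

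The first expansion is due to Fefferman [F2] and Bailey–Eastwood–Graham [BEG]. It holds for *Fefferman defining functions*, those with $J[r]=1+O(r^{n+1})$. The second is Hirachi's theorem [H1, Theorem 1]. It is proved for a smaller class of $r$, the smooth parts of asymptotic solutions of a lifted Monge–Ampère equation. Both are existence results, obtained by parabolic invariant theory.

To my knowledge, the best explicit information is the following.

* The coefficients are identified in weight $2$ in all dimensions, and up to weight $5$ for $n=2$ [G, HKN1, HKN2].
* The method of Kashiwara [K] and Boutet de Monvel [B] is an algorithm for any given Taylor coefficient of the singularity in Moser coordinates.
* Hirachi [H2] linked the Bergman and Szegő expansions through a one-parameter family of kernels.
* Formulas to all orders are known when there is a circle symmetry: for Hartogs domains [X2, §5], complete Reinhardt domains [EX], and disc and circle bundles ([EXX] and the references there). They use the semiclassical Bergman expansion on the base.

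### 1.2. New results

A *graph* is a finite directed multigraph, with loops allowed. Let $v(G)$, $e(G)$, $c(G)$ be its numbers of vertices, edges and connected components. Automorphisms act on both vertices and edges. The degree of a vertex is its in-degree plus its out-degree.

Call $G$ *strong* if each connected component is strongly connected. The empty graph and a single vertex are strong. Let $\mathcal G_j$ be the set of isomorphism classes of strong graphs with $e-v=j$ and all degrees at least $3$. This set is finite, since $2e\ge3v$ gives $v\le2j$.

Let $\Phi$ be a function of $\zeta\in\mathbb C^N$ and $h_{a\bar b}$ an invertible matrix. Define $G(\Phi;h)$ as follows. Place a copy of $\Phi$ at each vertex. For each edge, apply $\partial_{\bar b}$ to the copy at its tail and $\partial_a$ to the copy at its head, and contract with $h^{a\bar b}$. Then multiply the vertex factors. When $g=(\Phi_{a\bar b})$ is invertible, set
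$$\mathcal B_j(\Phi)=\sum_{G\in\mathcal G_j}\frac{(-1)^{v(G)+c(G)}}{|\operatorname{Aut}G|}\,G(\Phi;g),\qquad B_j[r]=\mathcal B_j(r_\#)\big|_{z_0=1}. \tag{1.2}$$
For example, $\mathcal B_0=1$ and
$$\mathcal B_1=\tfrac12g^{a\bar b}g^{c\bar d}\big(\Phi_{ac\bar b\bar d}-g^{e\bar f}\Phi_{ac\bar f}\Phi_{e\bar b\bar d}\big)=-S/2.$$
Lemma 2 below shows that $\mathcal B_j$ is a Weyl polynomial of weight $j$, with rational coefficients independent of the dimension.

For $\alpha>-1$, let $K_\alpha$ be the Bergman kernel for the measure $r^\alpha dV/\Gamma(\alpha+1)$, where $dV$ is Lebesgue measure. Let $K_{-1}$ be the Szegő kernel for $\delta(r)\,dV$. Every smooth positive surface measure has this form for some $r$. Put
$$\chi_\sigma(x)=\Gamma(\sigma)x^{-\sigma}\quad(\sigma\ne0,-1,\dots),\qquad \chi_{-l}(x)=\frac{(-1)^{l+1}}{l!}x^l\log x\quad(l=0,1,\dots).$$

**Theorem A.** *For every $\Omega$, every defining function $r$ and every real $\alpha\ge-1$,*
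$$K_\alpha(z,z)\sim\frac{J[r]}{\pi^n}\sum_{j=0}^\infty(-1)^jB_j[r]\,\chi_{n+1+\alpha-j}(r). \tag{1.3}$$
*That is, for each $m$, the difference between $K_\alpha(z,z)$ and any sufficiently long partial sum is $C^m$ up to $\partial\Omega$. In particular, for the Bergman kernel,*
$$\varphi=\frac{J[r]}{\pi^n}\sum_{j=0}^n(-1)^j(n-j)!\,B_j[r]\,r^j+O(r^{n+1}),\qquad \psi\sim\frac{(-1)^nJ[r]}{\pi^n}\sum_{l\ge0}\frac{B_{n+1+l}[r]}{l!}\,r^l. \tag{1.4}$$

No symmetry of $\Omega$ and no equation for $r$ is assumed, and the coefficients do not depend on $\alpha$.

To obtain exactly the form (1.1), define Weyl polynomials $E_k$ of weight $k$ by
$$\sum_{k\ge0}E_kx^k=\exp\Big(\frac{(-1)^n}{n!}\sum_{k\ge n+1}\frac{\Delta^{k-1}S}{k\cdot k!\,(k-n-1)!}\,x^k\Big).$$

**Theorem B.** *Both expansions (1.1) hold for every Fefferman defining function, with*
$$W_k=\frac{(-1)^k(n-k)!}{\pi^n}\,\mathcal B_k\quad(k\le n),\qquad W_{n+1+k}=\frac{(-1)^n}{\pi^n}\sum_{l=0}^k\frac{\mathcal B_{n+1+l}\,E_{k-l}}{l!}.$$

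This makes Hirachi's theorem explicit in all weights and removes its additional condition on $r$. The coefficients in Theorem A are moreover canonical.

**Theorem C.** *Let $\mathcal B'_j$ be Weyl polynomials of weight $j$, independent of the dimension, for which (1.3) holds with $\alpha=0$ for all $n$, $\Omega$ and $r$. Then $\mathcal B'_j=\mathcal B_j$ on every Kähler manifold.*

### 1.3. Inputs and credit

We use the following known description of the kernels. It is in [BS] for $\alpha=0,-1$ and in [E] for $\alpha>-1$. Throughout, $s=n+1+\alpha$.

**Fact.** There is a defining function $\rho$, with $-\rho$ strictly plurisubharmonic, and an extension $\rho(x,y)\in C^\infty(\overline\Omega\times\overline\Omega)$ with these properties:

* $\rho(x,x)=\rho(x)$;
* $\bar\partial_x\rho$ and $\partial_y\rho$ vanish to infinite order on the diagonal;
* $2\operatorname{Re}\rho(x,y)\ge\rho(x)+\rho(y)+c|x-y|^2$ for some $c>0$.

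Moreover,
$$K_\alpha(x,y)=a_1\,\rho(x,y)^{-s}+a_2\log\rho(x,y)+a_3,\qquad a_i\in C^\infty(\overline\Omega\times\overline\Omega), \tag{1.5}$$
with $a_2=0$ if $s\notin\mathbb Z$.

Graph sums like (1.2), and the cancellation over extreme strong components used in Lemma 1, come from Xu's work on the Tian–Yau–Zelditch expansion [X1, X2]. The sum (1.2) is the analogue of his formula for the twist by the canonical bundle. Expanding about the Siegel domain and inverting an operator there goes back to [F1, K, B]. The new step is Section 3, which identifies the calculus on the Siegel domain with the Wick calculus of the flat *ambient* metric. No parabolic invariant theory is used.

## 2. Graph identities

We work with a ring $\mathcal P$ and a quadratic potential $\Phi_0$ in one of two settings.

**(a)** $\mathcal P=\mathbb C[\zeta,\bar\zeta]$ with $\zeta\in\mathbb C^N$, and $\Phi_0=|\zeta|^2$.

**(b)** $\mathcal P=\mathbb C[\zeta,\bar\zeta,\zeta_0^{-1},\bar\zeta_0^{-1}]$ with $\zeta=(\zeta_0,\zeta',\zeta_n)\in\mathbb C^{n+1}$, and $\Phi_0=|\zeta'|^2-\zeta_0\bar\zeta_n-\zeta_n\bar\zeta_0$.

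Let $\gamma$ be the complex Hessian of $\Phi_0$. For $A,U\in\mathcal P$ define
$$A*U=\Big[\exp\big(\gamma^{a\bar b}\partial_{\eta_a}\partial_{\bar\eta_b}\big)\,A(\zeta,\bar\eta)\,U(\eta,\bar\eta)\Big]_{\eta=\zeta}.$$
The series terminates, because each contraction differentiates at least one variable that occurs polynomially. In (b) this uses $\gamma^{0\bar0}=0$. For the same reason, if $Q\in\varepsilon\mathcal P[[\varepsilon]]$, only finitely many $G(Q;\gamma)$ contribute to each power of $\varepsilon$.

Put $Y_b=\gamma^{a\bar b}\partial_{\zeta_a}$, and define $\mathsf N$ linearly by $\mathsf N(\zeta^{\mathbf a}\bar\zeta^{\mathbf b})=\zeta^{\mathbf a}Y^{\mathbf b}$. Leibniz's rule is the operator identity
$$\zeta^{\mathbf a}\,Y^{\mathbf b+\mathbf d}\,\zeta^{\mathbf c}=\mathsf N\big(\zeta^{\mathbf a}\bar\zeta^{\mathbf b}*\zeta^{\mathbf c}\bar\zeta^{\mathbf d}\big). \tag{2.1}$$
In (b), the rule extends to negative powers of $Y_0=-\partial_{\zeta_n}$ on any module where $Y_0$ is invertible. Indeed, $\zeta^{\mathbf c}$ is polynomial in $\zeta_n$, so the binomial series for commuting it past $Y_0^{-k}$ terminates.

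**Lemma 1.** *Let $Q\in\varepsilon\mathcal P[[\varepsilon]]$, let $g$ be the complex Hessian of $\Phi_0+Q$, and put*
$$Z=e^Q\,\frac{\det g}{\det\gamma}\sum_{j\ge0}\mathcal B_j(\Phi_0+Q).$$
*Then $Z*e^{-Q}=1$.*

*Proof.* We first show that
$$Z=\sum_{G\text{ strong}}\frac{(-1)^{v(G)+c(G)}}{|\operatorname{Aut}G|}\,G(Q;\gamma), \tag{2.2}$$
with no condition on degrees. The right side is the exponential of the same sum over nonempty strongly connected graphs. These are of three kinds. Write $Q''=(Q_{a\bar b})$.

1. The single vertex without edges contributes $Q$.
2. The directed cycle of length $m$ has $m$ automorphisms. The cycles therefore contribute
$$\sum_{m\ge1}\frac{(-1)^{m+1}}m\operatorname{tr}(\gamma^{-1}Q'')^m=\log\frac{\det g}{\det\gamma}.$$
3. Any other $G$ arises by subdividing the edges of a unique connected $G_0\in\mathcal G_j$ with $j\ge1$. The graphs over $G_0$ correspond to the orbits of $\operatorname{Aut}G_0$ on $\mathbb N^{\{\text{edges of }G_0\}}$, and $\operatorname{Aut}G$ is the stabilizer. So we may subdivide each edge independently, with overall factor $1/|\operatorname{Aut}G_0|$. This replaces $\gamma^{-1}$ on each edge by $\sum_m(-\gamma^{-1}Q'')^m\gamma^{-1}=g^{-1}$. At vertices of degree at least $3$ we may replace $Q$ by $\Phi_0+Q$.

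Exponentiating gives (2.2).

Next we label the vertices. Let $L_{ik}=\gamma^{a\bar b}\partial_{\bar\zeta^{(i)}_b}\partial_{\zeta^{(k)}_a}$. For any function $\omega$ on isomorphism classes of graphs,
$$\sum_G\frac{\omega(G)}{|\operatorname{Aut}G|}G(Q;\gamma)=\sum_{m\ge0}\frac1{m!}\sum_{(e_{ik})}\omega(G)\prod_{i,k}\frac{L_{ik}^{e_{ik}}}{e_{ik}!}\;Q(\zeta^{(1)})\cdots Q(\zeta^{(m)})\Big|_{\zeta^{(i)}=\zeta},$$
where on the right $G$ has the $m\times m$ adjacency matrix $(e_{ik})$.

Expand $Z*e^{-Q}$ in this way, and let $X$ be the set of vertices coming from $Z$. The exponential in the definition of $*$ becomes $\prod_i\prod_{k\notin X}e^{L_{ik}}$, which adds arbitrary edges with head outside $X$. Hence
$$Z*e^{-Q}=\sum_G\frac{(-1)^{v(G)}}{|\operatorname{Aut}G|}\,G(Q;\gamma)\sum_X(-1)^{c(G|_X)}.$$
Here $X$ runs over the vertex sets such that $G|_X$ is strong and no edge enters $X$ from outside.

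These sets are exactly the unions of *source components* of $G$, meaning strongly connected components that no edge enters. A nonempty graph has $k\ge1$ source components, so its inner sum is $(1-1)^k=0$. The empty graph contributes $1$. ∎

**Lemma 2.** *$\mathcal B_j(\Phi)$ is independent of the holomorphic coordinates. It is a Weyl polynomial of weight $j$, with rational coefficients independent of dimension and signature.*

*Proof.* Every vertex of a graph in $\mathcal G_j$ has both incoming and outgoing edges, so $\mathcal B_j$ depends only on the metric. It is clearly invariant under affine changes of coordinates, and $\mathcal B_j(c\Phi)=c^{-j}\mathcal B_j(\Phi)$.

It remains to show $\mathcal B_j(\Phi\circ F)(0)=\mathcal B_j(\Phi)(0)$ when $F(\zeta)=\zeta+O(|\zeta|^2)$. This is a rational identity in a finite jet of $\Phi$, so it suffices to prove it when $g(0)$ is positive definite. We may then assume that $\Phi=|\zeta|^2+O(|\zeta|^3)$ is a real polynomial.

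Use setting (a) with $Q=\varepsilon^{-2}\Phi(\varepsilon\zeta)-|\zeta|^2$. On $\mathbb C[\eta][[\varepsilon]]$ define, term by term,
$$(f,h)_\Phi=\pi^{-N}\int f\bar h\,e^{-Q}e^{-|\eta|^2}dV.$$
For a holomorphic polynomial $P$ we have $\pi^{-N}\int\bar\eta^{\mathbf b}Pe^{-|\eta|^2}dV=(Y^{\mathbf b}P)(0)$. By (2.1) and Lemma 1, the element $k_\Phi=\overline{Z(0,\bar\eta)}$ therefore satisfies $(f,k_\Phi)_\Phi=f(0)$ for all $f$. It is the only such element, since the form is positive definite modulo $\varepsilon$. Also
$$\overline{k_\Phi(0)}=\sum_j\varepsilon^{2j}\mathcal B_j(\Phi)(0).$$

By Laplace's method, $(f,h)_\Phi$ is the asymptotic expansion of the actual integral over $\{\varepsilon\eta\in O\}$, for any small neighbourhood $O$ of $0$. Change variables by $F_\varepsilon(\eta)=F(\varepsilon\eta)/\varepsilon$. This shows that $f\mapsto(f\circ F_\varepsilon)\det F_\varepsilon'$ is a bijective isometry from $(\,,)_\Phi$ to $(\,,)_{\Phi\circ F}$. It preserves evaluation at $0$, so it maps $k_\Phi$ to $k_{\Phi\circ F}$ and $k_\Phi(0)=k_{\Phi\circ F}(0)$. This proves invariance.

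Now evaluate (1.2) at the centre of Kähler normal coordinates. Only the tensors $\partial^p\bar\partial^q\Phi$ with $p,q\ge2$ survive. Each equals $-R^{(p,q)}$ plus a universal rational combination of partial contractions of products of lower-order curvature derivatives [X1, §2]. These identities do not involve the dimension or the signature. The weight is $j$ by scaling. ∎

## 3. The Siegel domain

Put $r_0(z,\bar w)=z_n+\bar w_n-z'\cdot\bar w'$, $r_0(z)=r_0(z,\bar z)$ and $\Omega_0=\{r_0>0\}$. Then $2\operatorname{Re}r_0(z,\bar w)\ge r_0(z)+r_0(w)$.

Let $h_\beta(x)=x_+^\beta/\Gamma(\beta+1)$, extended as a distribution to all real $\beta$, so that $h_{-1}=\delta$. We have
$$h_{\beta+1}'=h_\beta,\qquad xh_\beta=(\beta+1)h_{\beta+1}.$$
Modulo polynomials, we also have
$$\chi_\sigma'=-\chi_{\sigma+1},\qquad x\chi_{\sigma+1}=\sigma\chi_\sigma. \tag{3.1}$$

Let $\mathcal T$ be the span of the entire functions
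$$p(w')\int_0^\infty e^{-\tau w_n}\phi(\tau)\,d\tau,\qquad p\in\mathbb C[w'],\quad\phi\in C_c^\infty(0,\infty).$$
This space is stable under all $w_i$ and $\partial_i$, and $\partial_n$ is bijective on it. Its elements decrease rapidly on each region $\operatorname{Re}w_n\ge c|w'|^2-C$ with $c>0$. Their Fourier transforms in $\operatorname{Im}w_n$ vanish near $0$. Hence
$$\int P(w,\bar w)\,f(w)\,h_\beta(r_0(w))\,dV=0\qquad(f\in\mathcal T,\ P\text{ a polynomial}). \tag{3.2}$$
Integrals against $h_\beta(r_0)$ are distributional pairings. The rapid decrease justifies all integrations by parts below.

Use setting (b), with $z_i=\zeta_i/\zeta_0$. Let $\mathcal H$ be the span of the functions $F(\zeta)=\zeta_0^{-\kappa}f(z)$, where $\kappa\in s+\mathbb Z$, $f\in\mathcal T$, and a branch of $\zeta_0^{-s}$ is fixed with $1^{-s}=1$. The operators $Y_0$, $Y_i$ $(0<i<n)$ and $Y_n$ send $F$ to $\zeta_0^{-\kappa-1}$ times, respectively,
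$$-\partial_nf,\qquad \partial_if,\qquad \Big(\kappa+\sum_{k=1}^nz_k\partial_k\Big)f.$$
Thus $Y_0$ is invertible on $\mathcal H$, and (2.1) holds there. For $\mathbf b\in\mathbb Z\times\mathbb N^n$, write $|\mathbf b|=\sum_{i=0}^nb_i$ and $\bar w^{\mathbf b}=\bar w_1^{b_1}\cdots\bar w_n^{b_n}$.

**Lemma 3.** *For $F=\zeta_0^{-\kappa}f\in\mathcal H$ and $z\in\Omega_0$,*
$$(Y^{\mathbf b}F)(1,z)=\pi^{-n}\int\chi_{\kappa+|\mathbf b|}(r_0(z,\bar w))\,\bar w^{\mathbf b}f(w)\,h_{\kappa-n-1}(r_0(w))\,dV(w).$$

*Proof.* Call the right side $I(\mathbf b,F)$ and put $\beta=\kappa-n-1$. The factor $\chi(r_0(z,\bar w))\bar w^{\mathbf b}$ is antiholomorphic in $w$. Against such a factor, integration by parts gives
$$(-\partial_nf)\,h_{\beta+1}\ \rightsquigarrow\ fh_\beta,\qquad(\partial_if)\,h_{\beta+1}\ \rightsquigarrow\ \bar w_ifh_\beta\quad(0<i<n),$$
$$\Big(\kappa f+\sum_kw_k\partial_kf\Big)h_{\beta+1}\ \rightsquigarrow\ f\big[(\beta+1)h_{\beta+1}-(w_n-|w'|^2)h_\beta\big]=\bar w_nfh_\beta.$$
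So $I(\mathbf b,Y_iF)=I(\mathbf b+\mathbf e_i,F)$ for $0\le i\le n$. It follows that $I(\mathbf b,F)=I(0,Y^{\mathbf b}F)$, and it remains to show $I(0,F)=f(z)$.

For $\beta>-1$, this is the classical reproducing formula of the weighted Bergman space of $\Omega_0$. In general, write $h_\beta(r_0)=\partial_{\bar w_n}h_{\beta+1}(r_0)$ and integrate by parts. By (3.1) and (3.2), $I(0,\zeta_0^{-\kappa}f)=I(0,\zeta_0^{-\kappa-1}f)$. Iterating reduces to the case $\beta>-1$. ∎

Put $t=|\zeta_0|^2$ and $\mathcal A=\mathbb C[z,\bar z,t,t^{-1}]\subset\mathcal P$. To $A=\sum_ja_j(z,\bar z)t^j\in\mathcal A$ we attach a kernel and a distribution:
$$\mathbf k[A](z,w)=\pi^{-n}\sum_ja_j(z,\bar w)\,\chi_{s+j}(r_0(z,\bar w)),\qquad \mathbf m[A](w)=\sum_ja_j(w,\bar w)\,h_{\alpha-j}(r_0(w)).$$

**Lemma 4.** *Let $A,U\in\mathcal A$.*

*(i) For $f\in\mathcal T$ and $z\in\Omega_0$,*
$$\int\mathbf k[A](z,w)\,f(w)\,\mathbf m[U](w)\,dV(w)=\big(\mathsf N(A*U)\,\zeta_0^{-s}f\big)(1,z).$$

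*(ii) If this integral vanishes for $U=1$ and all $f$ and $z$, then $\mathbf k[A]$ is a polynomial.*

*Proof.* (i) By linearity, take $A=\zeta^{\mathbf a}\bar\zeta^{\mathbf b}$ with $|\mathbf a|=|\mathbf b|=j$, and $U=\zeta^{\mathbf c}\bar\zeta^{\mathbf d}$ with $|\mathbf c|=|\mathbf d|=i$. Apply Lemma 3 with multi-index $\mathbf b+\mathbf d$ to $\zeta^{\mathbf c}\zeta_0^{-s}f$. Here $\kappa=s-i$, so $\kappa+|\mathbf b+\mathbf d|=s+j$ and $\kappa-n-1=\alpha-i$. Multiply by $\zeta^{\mathbf a}$ and use (2.1).

(ii) Substitute $\bar w_n=r_0(z,\bar w)-z_n+z'\cdot\bar w'$ and use (3.1). After changing $\mathbf k[A]$ by a polynomial, which is harmless by (3.2), we may assume $A=\sum a_{\mu j}(z)\,\bar z'^\mu t^j$. By (i), the hypothesis becomes
$$\sum_{\mu,j}a_{\mu j}(z)\,\partial_{z'}^\mu(-\partial_n)^{j-|\mu|}f(z)=0.$$
Fix $z$ and $\mu$, and take $f(w)=(w'-z')^\mu\int e^{-\tau w_n}\phi(\tau)d\tau$. Since $\phi$ is arbitrary, $\sum_ja_{\mu j}(z)\tau^j=0$ for all $\tau>0$. Hence $A=0$. ∎

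## 4. Proof of Theorem A

### Step 1. Coordinates

Fix $x_0\in\partial\Omega$ and scale $\rho$ so that $\rho/r\to1$ at $x_0$. Write
$$\rho(x)=2\operatorname{Re}\Lambda(x)-H(x-x_0)+O(|x-x_0|^3),$$
where $\Lambda$ is the Levi polynomial and $H$ is a positive Hermitian form. Then $\operatorname{Re}\Lambda\ge c|x-x_0|^2$ on $\overline\Omega$ near $x_0$.

We use the usual construction of a peak function. Take a cutoff $\theta\ge0$ with small support, equal to $1$ near $x_0$. Solve $\bar\partial u=\Lambda^{-1}\bar\partial\theta$ on a pseudoconvex neighbourhood of $\overline\Omega$, and subtract a constant so that $\operatorname{Re}u\le-1$ on $\overline\Omega$. Then $\ell=(\theta/\Lambda-u)^{-1}$ is holomorphic near $\overline\Omega$ and equals $\Lambda+O(\Lambda^2)$ near $x_0$. It satisfies
$$\operatorname{Re}\ell=|\ell|^2\operatorname{Re}(\theta/\Lambda-u)\ge c'|x-x_0|^2\quad\text{on }\overline\Omega. \tag{4.1}$$

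Choose affine functions $z'$, vanishing at $x_0$, with $|z'|^2=H$ on the complex tangent space. The map $\Psi=(z',\ell)$ is holomorphic near $\overline\Omega$ and is a coordinate system near $x_0$.

In these coordinates we transform $r$ as a function and $K_\alpha$ with the usual two Jacobian factors. Since $J[r]=|\det\Psi'|^2J[r\circ\Psi^{-1}]\circ\Psi$, Lemma 2 shows that both sides of (1.3) transform in the same way. We keep the same letters for the transformed objects, and we extend $r$, $\rho$ and the $a_i$ smoothly across the boundary.

### Step 2. Scaling

Let $\delta_\varepsilon z=(\varepsilon z',\varepsilon^2z_n)$ and put
$$r_\varepsilon=\varepsilon^{-2}r\circ\delta_\varepsilon,\qquad\rho_\varepsilon(z,w)=\varepsilon^{-2}\rho(\delta_\varepsilon z,\delta_\varepsilon w),\qquad K^\varepsilon(z,w)=\varepsilon^{2s}K_\alpha(\delta_\varepsilon z,\delta_\varepsilon w).$$
The first two functions are smooth down to $\varepsilon=0$, where they equal $r_0(z)$ and $r_0(z,\bar w)$. Their Taylor coefficients in $\varepsilon$ are polynomials. Write $r_\varepsilon\sim r_0+\nu$ with $\nu\in\varepsilon\,\mathbb C[z,\bar z][[\varepsilon]]$.

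For asymptotic expansions in powers $\varepsilon^\mu$ and $\varepsilon^\mu\log\varepsilon$, write $\equiv$ when corresponding coefficients differ by polynomials. By (1.5),
$$K^\varepsilon=a_1\rho_\varepsilon^{-s}+\varepsilon^{2s}\big(a_2\log\rho_\varepsilon+2a_2\log\varepsilon+a_3\big), \tag{4.2}$$
with the $a_i$ evaluated at $(\delta_\varepsilon z,\delta_\varepsilon w)$.

So $K^\varepsilon$ has an asymptotic expansion, locally uniform on $\Omega_0\times\Omega_0$. Apart from polynomial coefficients, only integer powers of $\varepsilon$ occur. Their coefficients are finite sums of polynomials times $\chi_{s+j}(r_0(z,\bar w))$, $j\in\mathbb Z$. Every coefficient is holomorphic in $(z,\bar w)$, because $K^\varepsilon$ is, so the terms involving $\bar z$ or $w$ cancel. Thus
$$K^\varepsilon\equiv\mathbf k[A]\qquad\text{for some }A\in\mathcal A[[\varepsilon]].$$

### Step 3. The formal reproducing identity

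We claim that for $f\in\mathcal T$ and $z\in\Omega_0$,
$$\int\mathbf k[A](z,w)\,f(w)\,\mathbf m[e^{t\nu}](w)\,dV(w)=f(z)\qquad\text{in }\mathbb C[[\varepsilon]]. \tag{4.3}$$

Apply the reproducing property at $x=\Psi^{-1}(\delta_\varepsilon z)$ to the function $y\mapsto f(\delta_\varepsilon^{-1}\Psi(y))\det\Psi'(y)$, which is holomorphic near $\overline\Omega$. By (4.1), the point $w=\delta_\varepsilon^{-1}\Psi(y)$ satisfies $\operatorname{Re}w_n\ge c|w'|^2$ for all $y\in\overline\Omega$. Hence $f(w)=O(\varepsilon^\infty)$ where $|w|\ge\varepsilon^{-1/4}$, while $K_\alpha(x,y)=O(\varepsilon^{-2s})$ uniformly in $y$. The remaining points $y$ lie in the coordinate patch, again by (4.1).

Choose $\vartheta\in C_c^\infty(\mathbb C^n)$ equal to $1$ on the unit ball. We obtain
$$f(z)=\int u_\varepsilon\,h_\alpha(r_\varepsilon)\,dV+O(\varepsilon^\infty),\qquad u_\varepsilon(w)=\vartheta(\varepsilon^{1/4}w)\,K^\varepsilon(z,w)\,f(w).$$

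On the support of the cutoff, the differences $r_\varepsilon-r_0$ and $\rho_\varepsilon(z,w)-r_0(z,\bar w)$, together with their $w$-derivatives, are $O(\varepsilon(1+|w|)^3)=O(\varepsilon^{1/4})$. Only the part where $r_0(w)\ge-r_0(z)/2$ matters below. There $\operatorname{Re}\rho_\varepsilon\ge r_0(z)/8$, and we define $K^\varepsilon$ by (4.2). On this set the expansions of $K^\varepsilon(z,\cdot)$ and $r_\varepsilon$ hold with all derivatives, and the remainders of order $N$ are bounded by $\varepsilon^N$ times a polynomial in $|w|$.

Now apply Taylor's formula in $\lambda\in[0,1]$ to $\int u_\varepsilon\,h_\alpha\big(r_0+\lambda(r_\varepsilon-r_0)\big)dV$. Its $N$th derivative is
$$\int u_\varepsilon\,(r_\varepsilon-r_0)^N\,h_{\alpha-N}\big(r_0+\lambda(r_\varepsilon-r_0)\big)\,dV.$$
The argument of $h_{\alpha-N}$ has derivative $2+o(1)$ in $\operatorname{Re}w_n$. After $N+1$ integrations by parts in that variable, $h_{\alpha-N}$ is replaced by the polynomially bounded function $h_{\alpha+1}$. The rapid decrease of $f$ then bounds the integral by $O(\varepsilon^N)$. Therefore
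$$f(z)=\sum_{k<N}\frac1{k!}\int u_\varepsilon\,(r_\varepsilon-r_0)^k\,h_{\alpha-k}(r_0)\,dV+O(\varepsilon^N).$$

Insert the expansions of $K^\varepsilon$ and $r_\varepsilon$, and remove the cutoff at a cost $O(\varepsilon^\infty)$. The polynomial coefficients of $K^\varepsilon$ contribute nothing, by (3.2). Since $\mathbf m[e^{t\nu}]=\sum_k\nu^kh_{\alpha-k}(r_0)/k!$, this proves (4.3).

### Step 4. Solving the identity

In setting (b) we have $\Phi_0=-tr_0$. Take $Q=-t\nu$. Then $\Phi_0+Q$ is the Taylor series of $-(r_\varepsilon)_\#$, written in the coordinates $\zeta=(z_0,z_0z)$. In these coordinates $\det g/\det\gamma=J[r_\varepsilon]$.

By Lemma 2 and homogeneity in $z_0$, the series of Lemma 1 is
$$Z=e^{-t\nu}\,J[r_\varepsilon]\sum_j(-1)^jB_j[r_\varepsilon]\,t^{-j}\in\mathcal A[[\varepsilon]].$$
Lemmas 1 and 4(i) show that (4.3) also holds with $Z$ in place of $A$. Subtract the two identities and induct on the power of $\varepsilon$, using (3.2) and Lemma 4(ii). This gives $\mathbf k[A]\equiv\mathbf k[Z]$.

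By (3.1), $\chi_\sigma(r_\varepsilon)\equiv\sum_k(-\nu)^k\chi_{\sigma+k}(r_0)/k!$. Hence
$$K^\varepsilon(z,z)\equiv\frac{J[r_\varepsilon]}{\pi^n}\sum_j(-1)^jB_j[r_\varepsilon]\,\chi_{s-j}(r_\varepsilon). \tag{4.4}$$

### Step 5. Conclusion

The map $(z_0,z)\mapsto(z_0/\varepsilon,\delta_\varepsilon z)$ pulls $r_\#$ back to $(r_\varepsilon)_\#$. Thus $B_j[r_\varepsilon]=\varepsilon^{2j}B_j[r]\circ\delta_\varepsilon$. Also $J[r_\varepsilon]=J[r]\circ\delta_\varepsilon$.

Use Borel's lemma to sum the right side of (1.3) near $\partial\Omega$, and subtract the sum from $K_\alpha(z,z)$. The difference has the form $D=ar^{-s}+b\log r+c$, with $a,b,c$ smooth and $b=0$ if $s\notin\mathbb Z$. By (4.4), $\varepsilon^{2s}D\circ\delta_\varepsilon\equiv0$ at every boundary point. We show that $D$ is smooth. Grade Taylor series by their degree under $\delta_\varepsilon$.

Suppose $s\notin\mathbb Z$. If the Taylor series of $a$ had a lowest nonzero part $a^{(m)}$, the coefficient of $\varepsilon^m$ would be $a^{(m)}r_0^{-s}$ plus a polynomial. This is not a polynomial. So $a$ is flat along $\partial\Omega$, and $D$ is smooth.

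Suppose $s\in\mathbb Z$. If $b$ had a lowest nonzero part $b^{(m)}$, the coefficient of $\varepsilon^{2s+m}$ would be $b^{(m)}\log r_0$ plus a rational function. So $b$ is flat along $\partial\Omega$. Now suppose $D=\tilde a\,r^{-k}$ with $\tilde a$ smooth and $k\ge1$. The coefficient of $\varepsilon^{2s-2k}$ is $\tilde a(x_0)r_0^{-k}$, so $\tilde a$ vanishes on $\partial\Omega$ and $k$ can be lowered. By induction, $D$ is smooth.

This proves (1.3). Taking $\alpha=0$ gives (1.4). ∎

## 5. Proof of Theorem B

The ambient metric has determinant $(-1)^n|z_0|^{2n}J[r]$, so $S=-\Delta\log J[r]$. We will show that every smooth function $f(z)=O(r^{n+1})$ satisfies
$$f\sim\sum_{k\ge n+1}c_k\,r_\#^k\Delta^kf,\qquad c_k=\frac{(-1)^{n+1}}{n!\,k\cdot k!\,(k-n-1)!}. \tag{5.1}$$
Taking $f=\log J[r]$ then gives $J[r]\sim\sum_kE_k[r]\,r^k$, and substituting this into (1.4) proves the theorem.

We have $\Delta r_\#=n+1$ and $g^{a\bar b}(\partial_{\bar b}r_\#)\partial_a=z_0\partial_{z_0}$. Put $\square=r_\#\Delta$ and $\lambda_k=k(k-n)$. For $u$ of the form $|z_0|^{-2k}u_1(z)$, it follows that
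$$(\square+\lambda_k)(r_\#^ku)=r_\#^{k+1}\Delta u.$$
This has two consequences for functions of $z$:

* $r_\#^k\Delta^k=P_k(\square)$, where $P_k(x)=\prod_{i=0}^{k-1}(x+\lambda_i)$;
* $\prod_{m=n+1}^M(\square+\lambda_m)$ maps $O(r^{n+1})$ into $O(r^{M+1})$.

The numbers $\lambda_m$ with $m>n$ are distinct. It therefore suffices to show that $1-\sum_{k=n+1}^Mc_kP_k(x)$ vanishes at $x=-\lambda_m$ for $n<m\le M$.

We have $P_k(-\lambda_m)=\prod_{i<k}(i-m)(i+m-n)$, which is zero for $k>m$. Hence
$$\sum_{k=n+1}^Mc_kP_k(-\lambda_m)=\frac{(-1)^{n+1}}{n!\,(m-n-1)!}\sum_{k=n+1}^m(-1)^k\binom mk\omega(k),\qquad\omega(k)=\prod_{\substack{-n\le i\le m-n-1\\ i\ne0}}(k+i).$$
The polynomial $\omega$ has degree $m-1$, so $\sum_{k=0}^m(-1)^k\binom mk\omega(k)=0$. It also vanishes at $k=1,\dots,n$. The sum over $n<k\le m$ therefore equals $-\omega(0)=(-1)^{n+1}n!\,(m-n-1)!$, and the whole expression equals $1$. This proves (5.1). ∎

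## 6. Proof of Theorem C

Let $\phi(z')=|z'|^2+O(|z'|^3)$ be a germ of a Kähler potential on $\mathbb C^{n-1}$. Choose a smoothly bounded strictly pseudoconvex domain whose defining function near $0$ is $r=z_n+\bar z_n-\phi(z')$. In the coordinates $(z_0,z',\xi=z_0z_n)$,
$$r_\#=\xi\bar z_0+z_0\bar\xi-|z_0|^2\phi(z').$$

By the coordinate formulas for the curvature and the connection, a Weyl polynomial $W$ of weight $j$ is a dimension-independent combination of graph values with all degrees at least $3$. At $z_0=1$, $z'=0$, the inverse metric pairs $z_0$ only with $\bar\xi$, and $\xi$ only with $\bar z_0$. Derivatives of $r_\#$ of order at least $3$ involving $\xi$ or $\bar\xi$ vanish. So only the $z'$ indices contribute, and $W[r](0,z_n)=(-1)^jW(\phi)(0)$. Also $J[r](0,z_n)=1$.

Along $z'=0$, the expansion (1.3) with $\alpha=0$ thus reads
$$K_0\sim\pi^{-n}\sum_j\mathcal B_j(\phi)(0)\,\chi_{n+1-j}(2\operatorname{Re}z_n).$$
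The same holds with $\mathcal B'_j$. The constant coefficients of such an expansion are unique, so $\mathcal B'_j(\phi)(0)=\mathcal B_j(\phi)(0)$. ∎

## 7. Leading terms and comparison with known constants

Below, dots denote terms that are at least cubic in the curvature, or quadratic and involving the Ricci tensor or its derivatives. We write $\|R^{(p,q)}\|^2$ for the contraction of $R^{(p,q)}$ with its conjugate.

**Proposition 5.** *For $j\ge1$,*
$$\mathcal B_j=-\frac{\Delta^{j-1}S}{(j+1)!}+\frac1{2(j+1)}\sum_{\substack{p+q=j+2\\ p,q\ge2}}\frac{(p-1)(q-1)}{p!\,q!}\,\|R^{(p,q)}\|^2+\cdots.$$

*Proof.* Work at the centre of normal coordinates. Write $\Phi$ as a Hermitian form plus $Q$, and let $\Delta_0$ be the flat Laplacian. The loopless two-vertex graphs give $-\frac12\sum\|R^{(p,q)}\|^2/(p!\,q!)+\cdots$.

The one-vertex graph gives $\Delta_0^{j+1}Q/(j+1)!$. Up to a constant, $\log|\det g|=\Delta_0Q-\frac12Q_{a\bar b}Q^{a\bar b}+O(Q^3)$. Applying $\Delta_0^j$ yields
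$$\Delta_0^{j+1}Q=-\Delta^{j-1}S+\tfrac12\sum\binom j{p-1}\|R^{(p,q)}\|^2+\cdots.$$
Add the two contributions and use $pq-(j+1)=(p-1)(q-1)$. ∎

Let $r$ be a Fefferman defining function, with $J[r]=1+\mathcal O\,r^{n+1}$. By Section 5, $\Delta^{n+1}\log J[r]=(-1)^{n+1}((n+1)!)^2\mathcal O$ on $\partial\Omega$ at $z_0=1$. So in every dimension,
$$\psi|_{\partial\Omega}=-\frac{(n+1)!}{(n+2)\pi^n}\,\mathcal O+\frac{(-1)^n}{2(n+2)\pi^n}\sum_{\substack{p+q=n+3\\ p,q\ge2}}\frac{(p-1)(q-1)}{p!\,q!}\,\|R^{(p,q)}\|^2+\cdots.$$

Two published constants give independent checks.

* For $n=2$, the nonlinear terms of weight $3$ vanish on the boundary, and $\mathcal O=4\eta_1$ in Graham's notation. We get $\psi|_{\partial\Omega}=\frac2{\pi^2}(-3\eta_1)$, as in [G].
* For $n\ge3$ and $\alpha=-1$, the Szegő kernel has relative second-order term $\|R\|^2r^2/(24(n-1)(n-2))$. At the origin of Moser coordinates $\|R\|^2=16\|A^0_{2\bar2}\|^2$. This gives the constant $2/(3(n-1)(n-2))$ of [HKN1].
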